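\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\dist}{\operatorname{dist}}

\title{\bf Cold-Start Sampling over Polytopes in Matrix-Multiplication Time
via Dimensional Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

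\begin{document}
\maketitle

\begin{abstract}
Let $K\subset\R^d$ be a polytope given by $m$ inequalities and contained in a ball of radius $R$, and let $f$ be a convex function on $K$ given by its values. From a warm start, the soft-threshold Dikin walk of Mangoubi and Vishnoi samples from $\pi\propto e^{-f}$ in $\Ot(md+dL^2R^2)$ steps if $f$ is $L$-Lipschitz, and in $\Ot(md+d\beta R^2)$ steps if $f$ is $\beta$-smooth. Each step costs $O(md^{\omega-1})$ operations. We remove both the term $md$ and the warm start. With $T=\min\{md^{\omega-1},\,md+\sqrt m\,d^2\}$, our algorithm takes $\Ot((1+L^2R^2)T)$ operations in the first case, and $\Ot((1+\sqrt\beta R)T+d^2\beta R^2)$ expected operations in the second. So a uniform or log-linear sample from any polytope costs no more than a single Dikin step, up to polylogarithmic factors. This is matrix-multiplication time when $m=O(d)$, and nearly linear time when $m\ge d^2$. The proof combines a quantitative form of Parisi--Sourlas dimensional reduction with fast algorithms for projecting onto an intersection of low-dimensional convex constraints.
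\end{abstract}

\tableofcontents

\section{Introduction}

The input to our problem is a bounded polytope $K=\{x\in\R^d:Ax\le b\}$, with $A\in\R^{m\times d}$, and an oracle for the values of a convex function $f:K\to\R$. The goal is a random point whose law is close in total variation (TV) to $\pi\propto e^{-f}\mathbf 1_K$. Constrained Bayesian posteriors and the exponential mechanism of differential privacy both have this form.

One can ignore the inequalities and use only membership tests. Rounding a general log-concave distribution in this model takes $\widetilde\Theta(d^3)$ queries \cite{LPST}, and a direct test costs $O(md)$ operations. Algorithms that do use the inequalities begin with the Dikin walk of Kannan and Narayanan \cite{KN}. It needs $\Ot(md)$ steps from a warm start when $f\equiv0$, at $O(md^{\omega-1})$ operations per step. Weighted versions need $\Ot(d^2)$ steps from a warm start \cite{CK} and $\Ot(d^{41/16})$ from a cold start \cite{Kook}. Gu, Shi, Tian and Yang \cite{GSTY} recently sampled the uniform distribution from a cold start with $\Ot(m)$ steps of the same cost, so in $\Ot(m^2d^{\omega-1})$ operations.

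For nonconstant $f$, the closest work is that of Mangoubi and Vishnoi \cite{MV}, which improves on \cite{NR}. Suppose $K$ lies in a ball of radius $R$ and $f$ is $L$-Lipschitz. From a $w$-warm start, their walk reaches TV error $\delta$ after
\begin{equation}\label{eq:MV}
O\big((md+dL^2R^2)\log(w/\delta)\big)
\end{equation}
steps, each with one evaluation of $f$ and $O(md^{\omega-1})$ operations. If $f$ is $\beta$-smooth, $\beta$ takes the place of $L^2$. The cost of a step was later reduced to $\Ot(\mathrm{nnz}(A)+d^2)$ \cite{MV24}, and the mixing analysis was extended in \cite{JC}.

These bounds are far above the cost of \emph{optimizing} a linear function over $K$. That takes matrix-multiplication time when $m=O(d)$ \cite{CLS,LP}, and nearly linear time when $A$ is tall and dense \cite{BLL}. We show that sampling is equally fast for $m=O(d)$ and for $m\ge d^2$, and we improve \eqref{eq:MV} for all $m$.

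\section{Our results}

We write $|\cdot|$ for the Euclidean norm and $\BB(x,r)$ for a Euclidean ball. We fix $\omega\in(2,\frac52]$ such that $d\times d$ matrices can be multiplied in $O(d^\omega)$ operations. By \cite{OAI}, any $\omega>9/4$ is allowed. Real arithmetic, comparisons, elementary functions, and scalar uniform or Gaussian draws have unit cost. Put
\[
T(m,d):=\min\big\{md^{\omega-1},\ md+\sqrt m\,d^2\big\}.
\]

\begin{theorem}[Sampling from a cold start]\label{thm:main}
Suppose we are given $\delta\in(0,\frac12)$, a polytope $K=\{x:Ax\le b\}$ with balls $\BB(x_0,r)\subseteq K\subseteq\BB(x_0,R)$, a number $L$, and a value oracle for a convex $L$-Lipschitz function $f:K\to\R$. One can output a point whose law is within TV distance $\delta$ of $\pi\propto e^{-f}\mathbf 1_K$, evaluating $f$ only in $K$, at either of the following costs.
\begin{enumerate}
\item[(a)] $\Ot(1+L^2R^2)$ evaluations and $\Ot\big((1+L^2R^2)\,T(m,d)\big)$ operations.
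\item[(b)] If $f$ is $\beta$-smooth for a given $\beta\ge0$: $\Ot(d+d\beta R^2)$ evaluations and
\[
\Ot\big((1+\sqrt\beta R)\,T(m,d)+d^2\beta R^2\big)
\]
operations, both in expectation.
\end{enumerate}
For linear $f$ the cost is $\Ot(T(m,d))$. Here $\Ot$ hides a fixed power of $\log\frac{mR(2+LR+\beta R^2)}{r\delta}$.
\end{theorem}

In (b), $L$ occurs only in the logarithm. It is not an extra hypothesis: a smooth $f$ is $(|\nabla f(x_0)|+\beta R)$-Lipschitz on $K$, and $d+1$ evaluations give an adequate upper bound for this number.

For the uniform distribution, the theorem improves on \cite{GSTY} by a factor of at least $m$. For $m\ge d^2$ it is optimal up to polylogarithmic factors. To see this, describe $[-1,1]^d$ by its facets and $m-2d$ copies of $x_1\le2$. Changing a single zero coefficient in one copy to $100$ removes a constant fraction of the volume, so any sampler must read $\Omega(md)$ entries. For $m=O(d)$, a polynomially faster sampler for linear $f$ would improve on the fastest known algorithm for linear programming \cite{LP}. Indeed, a sample from $e^{-t\ip cx}\mathbf 1_K$ has expected suboptimality at most $d/t$.

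\paragraph{Detailed comparison to \cite{MV}.}
Up to polylogarithmic factors, part (a) saves a factor $md$ on the first term of \eqref{eq:MV} and a factor $d$ on the second, in both evaluations and operations. Part (b) uses no more evaluations than \cite{MV}. It saves a factor of at least $d^{\omega-1}$ in operations for every $\beta$, and at least $md$ when $\beta R^2=O(1)$. Neither part needs a warm start, whereas $\log w$ is of order $d$ or more when the walk is started in the inner ball.

In one respect \eqref{eq:MV} remains stronger. It is linear in $\log(1/\delta)$ and, given the warm start, independent of $r$. Our polylogarithmic factor has large degree. We therefore do not improve the infinity-distance corollaries of \cite{MV}, which take $\delta$ exponentially small in $d$.

\paragraph{Explicit losses.}
When $f$ is an explicit piecewise linear function, the polynomial dependence on $LR$ disappears too. We state this for the hinge loss.

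\begin{corollary}
Let $f(x)=\sum_{j=1}^n\max\{0,\alpha_j-\ip{c_j}{x}\}$, where each term is at most a given $U$ on $K$. Then $\pi$ can be sampled to TV error $\delta$ in $\Ot(T(m+n,d+n))$ operations, with $U$ and $R$ entering only through logarithms.
\end{corollary}
\begin{proof}
Add variables $t_j$ with $\max\{0,\alpha_j-\ip{c_j}x\}\le t_j\le U+2+\log(n/\delta)$. The resulting polytope contains a ball of radius $\min\{r,1\}$. Under the density $\propto e^{-\sum t_j}$ on it, the law of $x$ is within $\delta/2$ of $\pi$. Apply the linear case of Theorem \ref{thm:main}.
\end{proof}

\section{Overview of the proof of Theorem \ref{thm:main}}

\paragraph{Replacing the walk by a surface.}
Parisi and Sourlas \cite{PS} discovered the following identity. If $\phi:\R^2\to\R^d$ solves $-\Delta\phi+\nabla U(\phi)=\xi$, with $\xi$ a suitably normalized white noise, then $\phi(0)$ has density $\propto e^{-U}$. Rigorous versions are in \cite{KLP,ADG}. For convex $U$, the equation says that $\phi$ minimizes a convex functional.

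We need a finite version with hard constraints and inverse-polynomial error. We use $(1-\Delta)^k$ in place of the Laplacian, with $k$ logarithmic. Then $\phi$ is described by $q=\Ot(1)$ Fourier modes on a torus. We prove the required estimate by Gaussian integration by parts and the decay argument of Combes and Thomas \cite{CT}.

\paragraph{Computing the surface.}
The surface must stay in $K$, which is a continuum of linear constraints. However, all constraints coming from the $i$th facet involve only the $q$ Fourier coefficients of $\ip{a_i}\phi$. So we have a projection problem with $m$ convex constraints, each of dimension $\Ot(1)$. We know no convenient explicit barrier for these constraints. We use the entropic barrier \cite{BE}, which we can afford to evaluate only to low accuracy.

Our first solver computes $\Ot(1)$ matrix products and inverses. Between them it runs stochastic mirror descent on a residual, whose coordinates it samples without forming the whole vector. This idea is taken from the linear programming algorithm of \cite{LP}. Our analysis for convex blocks compares the iterates directly with the optimum, so that constant accuracy in each block is enough. The second solver, for tall matrices, is a sampled robust interior-point method in the line of \cite{CLS,LSZ,BLN}. The closest earlier bound for tall programs with convex blocks is $\Ot(md+\sqrt m\,d^6)$, with exact barrier oracles \cite{LPT}.

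\paragraph{Adding the function $f$.}
For Lipschitz $f$ we use the reduction of Gopi, Lee and Liu \cite{GLL}, based on the proximal sampler \cite{LST}. It calls $\Ot(1+L^2R^2)$ Gaussians restricted to $K$. The evaluation count in (a) is theirs, and our contribution is the arithmetic cost.

For smooth $f$ we put $f$ into the functional, and minimize by an accelerated variance-reduced method as in \cite{Lan,Nit}. Quadrature to accuracy $\eps$ costs order $1/\eps$, which is too much for small $\delta$. We therefore reveal the sample gradually, by stochastic localization \cite{Eld} with doubling precision (compare \cite{Wai}). Each stage is a rejection test that is evaluated lazily, as in the series method \cite{Dev}. It needs accuracy $\eps$ only with probability about $\eps$.

\section{Can sampling be as cheap as least squares for every $m$?}

The ideal bound for linear $f$ would be $\Ot(md+d^\omega)$. We reach it for $m=\Ot(d)$ and for $m\ge d^2$. In between we fall short, by a factor of at most $d^{\omega-2}$. The sampler uses Theorem \ref{thm:proj} as a black box, so a faster algorithm for that optimization problem would replace $T(m,d)$ throughout. We also do not know whether $\Ot(1+LR)$ projections suffice in (a), or whether the dependence on $\log(1/\delta)$ can be made linear.

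\section{Algorithm}\label{sec:alg}

Translate and scale so that $x_0=0$ and $R=1$. From now on $\rho$ is a large size parameter, $\Ot$ hides powers of $\log\rho$, and $c,C$ are absolute constants. An event holds \emph{w.h.p.}\ if it fails with probability at most $\rho^{-C}$, where $C$ can be made as large as we wish. A \emph{negligible} error is one of that size. Each lemma will be applied with $\rho$ a fixed power of $m(2+L+\beta)/(r\delta)$. A pair $(K,h)$ is \emph{regular} if $d\le\rho$, $\BB(0,1/\rho)\subseteq K\subseteq\BB(0,\rho)$, and $h$ is convex and $\rho$-Lipschitz on $K$.

\paragraph{The random surface.}
In this paragraph and in Section \ref{sec:ps}, $\pi$ denotes the number. Let $k=\lceil C\log\rho\rceil$, $\ell=k^2$ and $\TT=(\R/\ell\mathbb Z)^2$. Define
\[
P=(1-\Delta)^k,\qquad Q=4\pi k(1-\Delta)^{k-1},\qquad \|\phi\|_P^2=\ip\phi{P\phi}_{L^2}.
\]
Let $\cH$ be the space of real trigonometric polynomials on $\TT$ with frequencies $p\in\frac{2\pi}\ell\mathbb Z^2$, $|p|\le1$. It has dimension $q\le\ell^2$ and carries the $L^2$ inner product. Let $\Pi$ be the orthogonal projection onto $\cH$. All these operators act on each component of a vector-valued function. Draw a centered Gaussian $\xi\in\cH^d$ with covariance $\Pi Q$, and set
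\begin{equation}\label{eq:program}
\cE_h(\phi)=\tfrac12\|\phi\|_P^2+\int_\TT h(\phi(s))\,ds-\ip\xi\phi,
\qquad
\psi=\operatorname*{arg\,min}_{\phi\in\cH^d,\ \phi(\TT)\subseteq K}\cE_h(\phi).
\end{equation}
We will show that $\psi(0)$ is essentially a sample from $\nu_h\propto e^{-|x|^2/2-h(x)}\mathbf 1_K$.

\paragraph{The outer loops.}
For $\lambda\ge1$ and $v\in\R^d$ let
\[
\gamma_{\lambda,v}\propto e^{-\lambda|x|^2/2+\ip vx}\mathbf 1_K,\qquad \pi_{\lambda,v}\propto e^{-f}\gamma_{\lambda,v}.
\]
After scaling by $\sqrt\lambda$, both have the form $\nu_h$. It suffices to sample $x\sim\pi_{1,0}$, because accepting $x$ with probability $e^{(|x|^2-1)/2}\ge e^{-1/2}$ gives the target law. Every rejection loop is stopped after $O(\log\rho)$ trials. A sample that should lie in $K$ and does not is replaced by $0$.

\medskip\noindent
\textbf{Algorithm 1 (Lipschitz $f$).} Set $\eta=1/(C(1+L^2)\log\rho)$ and $x=0$. Repeat the following $\lceil C\eta^{-1}\log\rho\rceil$ times, then output $x$.
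\begin{enumerate}
\item Draw $y\sim N(x,\eta I)$.
\item Draw independent $x',x''\sim\gamma_{1+1/\eta,\,y/\eta}$ by Proposition \ref{prop:gauss}. With probability $\min\{1,e^{f(x'')-f(x')-1}\}$ set $x=x'$. Otherwise repeat this step.
\end{enumerate}

\noindent
\textbf{Algorithm 2 (smooth $f$).} Set $v=0$. For $\lambda=1,2,4,\dots$ up to $\rho^C$, do the following, then output the last $y$.
\begin{enumerate}
\item Draw $y\sim\pi_{\lambda,v}*N(0,I/\lambda)$ by Lemma \ref{lem:lazy}.
\item Set $v\leftarrow v+\lambda y$.
\end{enumerate}

\section{Proof of Theorem \ref{thm:main}}

\subsection{Bounding the error of dimensional reduction}\label{sec:ps}

Cauchy--Schwarz in Fourier space gives $\|\phi\|_\infty+\|\nabla\phi\|_\infty\le C\|\phi\|_P$, on $\TT$ and on $\R^2$. Writing $\delta_s$ for a point mass, we also have
\begin{equation}\label{eq:high}
\|(I-\Pi)g\|_{P^{-1}}\le2^{-k/2}\|g\|_{L^2},\qquad \|(I-\Pi)\delta_s\|_{P^{-1}}\le C2^{-k/2}.
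\end{equation}
Let $D=\{s\in\R^2:|s|\le\ell/2\}$ and $\eps_0=Ce^{-k/10}$.

\begin{lemma}\label{lem:green}
Let $\Lambda\ge1$, and let $W,W'$ be continuous symmetric matrix fields on $\TT$ with $0\preceq W,W'\preceq\Lambda I$. Put $\cG=(P+W)^{-1}$ and $u=\cG(a\delta_0)$, where $a\in\R^d$, $|a|\le1$. There is $\tilde u:\R^2\to\R^d$ such that:
\begin{enumerate}
\item[(i)] $\big|\int_D(I+W)\tilde u-a\big|\le\Lambda\eps_0$;
\item[(ii)] $|(\cG\,\partial_j\Pi Qu)(s)+2\pi s_j\tilde u(s)|\le\Lambda\eps_0$ for $s\in D$ and $j=1,2$;
\item[(iii)] $|\ip u{\Pi Qu'}|\le\Lambda\eps_0$ if $u'=(P+W')^{-1}(a'\delta_s)$ with $|a'|\le1$ and $|s|=\ell/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $W$ periodically to $\R^2$. For $\vartheta\in\mathbb C^2$ with $|\vartheta|\le1/(4k)$, the operator $P_\vartheta=e^{\vartheta\cdot s}Pe^{-\vartheta\cdot s}$ has symbol $(1+|p|^2+2ip\cdot\vartheta-\vartheta\cdot\vartheta)^k$. Its ratio to the symbol of $P$ is within $e^{1/3}-1<\frac12$ of $1$. Since $W\succeq0$, the Lax--Milgram lemma gives a solution of $(P_\vartheta+W)u_\vartheta=a\delta_0$ on $\R^2$, analytic in $\vartheta$, with $\|u_\vartheta\|_P\le C$. Put $\tilde u=u_0$. The identity $u_\vartheta=e^{\vartheta\cdot s}\tilde u$ holds for imaginary $\vartheta$, hence for all these $\vartheta$. Therefore
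\begin{equation}\label{eq:decay}
\|e^{\vartheta\cdot s}\tilde u\|_P\le C,\qquad |\tilde u(s)|\le Ce^{-|s|/(4k)},\qquad u=\sum_{n\in\mathbb Z^2}\tilde u(\cdot+\ell n).
\end{equation}
At distance $\ell/2$ the decay factor is $e^{-k/8}$.

Testing the equation against constants gives $\int_{\R^2}(I+W)\tilde u=a$. With \eqref{eq:decay} this proves (i).

We have $\|u\|_P\le C$ and $Pu=a\delta_0-Wu$, so $\|(I-\Pi)u\|_P\le C\Lambda2^{-k/2}$ by \eqref{eq:high}. The symbols of $Q$ and $\partial_jQ$ are at most $Ck$ times that of $P$. So deleting $\Pi$ in (ii) or (iii) changes the left side by at most $Ck\Lambda2^{-k/2}$, and we delete it.

The commutator of $P$ with multiplication by $s_j$ is $-2k(1-\Delta)^{k-1}\partial_j=-\partial_jQ/(2\pi)$. As $s_j\delta_0=0$, it follows that $(P+W)(s_j\tilde u)=-\partial_jQ\tilde u/(2\pi)$. Hence $\cG\partial_jQu$ is the periodization of $-2\pi s_j\tilde u$. For $s\in D$ and $n\ne0$ we have $|s+\ell n|\ge\ell|n|/2$, so \eqref{eq:decay} gives (ii).

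For (iii), $\ip u{Qu'}=\sum_{s'}\ip{\tilde u}{Q\tilde u'_{s'}}_{L^2(\R^2)}$, where $s'$ ranges over $s+\ell\mathbb Z^2$ and $\tilde u'_{s'}$ is the solution on the plane with source at $s'$. Multiply the two factors by $e^{\vartheta\cdot(\cdot)}$ and $e^{-\vartheta\cdot(\cdot)}$, with $\vartheta=s'/(4k|s'|)$. The conjugated $Q$ still has symbol at most $Ck$ times that of $P$. By \eqref{eq:decay} the term is at most $Cke^{-|s'|/(4k)}$. Summing proves (iii).
\end{proof}

\begin{lemma}[Approximate Stein identity]\label{lem:stein}
Let $V:\R^d\to\R$ be convex and $\Lambda$-smooth, with $\Lambda\ge1$, and put $U=\frac12|x|^2+V$. Let $\phi$ minimize $\cE_V$ over all $\phi$ with $\|\phi\|_P<\infty$, and let $X=\phi(0)$. For every smooth bounded $g$ with $|\nabla g|\le1$,
\[
\big|\E[\nabla g(X)-g(X)\nabla U(X)]\big|\le C\ell\Lambda^2\eps_0 .
\]
\end{lemma}

\begin{proof}
Mollifying $V$ changes $\nabla V$ and $\phi$ by uniformly small amounts. So we may assume that $V$ is smooth, with bounded derivatives of each order at least two. The minimizer solves $P\phi+\nabla V(\phi)=\xi$. By the implicit function theorem it has bounded first and second derivatives in $\xi$. The first is $\cG=(P+W)^{-1}$, where $W=\nabla^2V(\phi)$.

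Put $F(s)=\E[g(X)\nabla U(\phi(s))]$, $a=\nabla g(X)$ and $u=\cG(a\delta_0)$. The gradient of $g(X)$ with respect to $\xi$ is $\Pi u$. Let $Y(\xi)$ be one component of $\nabla U(\phi(s))$. Translating $\xi$ translates $\phi$, so $\partial_{s_j}Y=\ip{\nabla_\xi Y}{\partial_j\xi}$. Gaussian integration by parts gives
\[
\E\big[g(X)\ip{\nabla_\xi Y}{\partial_j\xi}\big]
=\E\ip{\nabla_\xi Y}{\partial_j\Pi Qu}+\E\big[g(X)\operatorname{tr}(\nabla^2_\xi Y\,\partial_j\Pi Q)\big].
\]
The trace vanishes because $\partial_j\Pi Q$ is antisymmetric. By Lemma \ref{lem:green}(ii), for $s\in D$,
\[
\partial_jF(s)=\E\big[(I+W(s))(\cG\partial_j\Pi Qu)(s)\big]=-2\pi s_j\,\E[(I+W(s))\tilde u(s)]+O(\Lambda^2\eps_0).
\]
Let $\bar F$ be the average of $F$ over $\partial D$. Polar coordinates and Lemma \ref{lem:green}(i) give
\[
\bar F-F(0)=\frac1{2\pi}\int_D\frac{s\cdot\nabla F(s)}{|s|^2}\,ds=-\E\nabla g(X)+O(\ell\Lambda^2\eps_0).
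\]

It remains to bound $\bar F$. Integrating the equation gives $\int\nabla U(\phi)=\int\xi$. By translation invariance, $\E\nabla U(\phi(s))=0$ for every $s$, so $F(s)$ is a covariance. Let $\xi_t=t\xi+\sqrt{1-t^2}\,\xi'$, with $\xi'$ an independent copy of $\xi$. The Gaussian covariance formula reads
\[
\operatorname{Cov}(g(X),Y)=\int_0^1\E\ip{u(\xi)}{\Pi Q\,\nabla_\xi Y(\xi_t)}\,dt .
\]
Here $\nabla_\xi Y(\xi_t)=\Pi(P+W')^{-1}(a'\delta_s)$ for some $0\preceq W'\preceq\Lambda I$ and $|a'|\le1+\Lambda$. Lemma \ref{lem:green}(iii), applied to the component in any unit direction, gives $|\bar F|\le2\Lambda^2\eps_0$.
\end{proof}

\begin{proposition}\label{prop:ps}
If $(K,h)$ is regular, then $\psi(0)$ can be coupled with $X^*\sim\nu_h$ so that
\[
\mathbb P\big(|\psi(0)-X^*|>e^{-ck}\big)\le e^{-ck}.
\]
\end{proposition}

\begin{proof}
Extend $h$ to a convex $\rho$-Lipschitz function on $\R^d$, and assume $h(0)=0$. Put $\Lambda=e^{k/100}$ and $V(x)=\min_{x'\in K}\{h(x')+\frac\Lambda2|x-x'|^2\}$. This function is convex and $\Lambda$-smooth. Moreover,
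\begin{equation}\label{eq:moreau}
V\le h\ \text{ on }K,\qquad V\ge h+\tfrac\Lambda4\dist(\cdot,K)^2-\rho^2/\Lambda\ \text{ on }\R^d.
\end{equation}
Take $U,\phi,X$ as in Lemma \ref{lem:stein}, and let $\nu'\propto e^{-U}$ on $\R^d$. We make three comparisons. Each has error $\rho^Ce^{-ck}$, which suffices because $k\ge C\log\rho$.

\emph{From $X$ to $\nu'$.} Let $p$ be the density of $X+\sigma Z$, where $Z\sim N(0,I)$ and $\sigma=e^{-k/30}$. For a smooth vector field $G$ with $|G|\le1$, put $g=G*N(0,\sigma^2I)$. Its components are $1/\sigma$-Lipschitz, and
\[
\int G\cdot(\nabla p+p\nabla U)=\E\big[g(X)\cdot\nabla U(X)-\operatorname{div}g(X)\big]+O(\Lambda\sigma\sqrt d).
\]
By Lemma \ref{lem:stein}, $\|\nabla p+p\nabla U\|_{L^1}\le Cd(\ell\Lambda^2\eps_0/\sigma+\Lambda\sigma)\le Cde^{-ck}$. Cheeger's inequality for $1$-strongly log-concave measures \cite{BGL} gives
\[
\|p-\nu'\|_{L^1}\le C\int|\nabla(p/\nu')|\,d\nu'=C\|\nabla p+p\nabla U\|_{L^1}.
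\]

\emph{From $\nu'$ to $\nu_h$.} On $K$ the unnormalized densities differ by a factor at most $e^{\rho^2/\Lambda}$. By scaling, the integral of $e^{-|x|^2/2-h}$ over $(1+t)K$ is at most $e^{2\rho^2t}$ times its integral over $K$. Points outside $(1+t)K$ have distance at least $t/\rho$ from $K$. Integrating over $t$ and using \eqref{eq:moreau} gives $\nu'(K^c)=O(\rho^3\Lambda^{-1/2})$.

\emph{From $\phi$ to $\psi$.} Let $\Xi=\|\xi\|_{P^{-1}}+\rho\ell$, so that $\E\Xi^2\le(k\rho)^C$. From $\cE_V(\phi)\le\cE_V(0)\le0$ and \eqref{eq:moreau},
\[
\|\phi\|_P\le3\Xi,\qquad \Lambda\int\dist(\phi(s),K)^2\,ds\le6\Xi^2.
\]
The function $s\mapsto\dist(\phi(s),K)$ is $C\Xi$-Lipschitz. Integrating over a disc around its maximum shows that it is at most $C\Xi\Lambda^{-1/4}$. The equation for $\phi$ and \eqref{eq:high} give $\|(I-\Pi)\phi\|_P\le3\cdot2^{-k/2}\Lambda\Xi$. So every value of $\Pi\phi$ is within $\epsilon=C\Xi\Lambda^{-1/4}$ of $K$. Then $\phi'=\Pi\phi/(1+\rho\epsilon)$ is feasible in \eqref{eq:program}, and $\|\phi'-\phi\|_P\le C\rho\Xi\epsilon$. By \eqref{eq:moreau},
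\[
\cE_V(\psi)\le\cE_h(\psi)\le\cE_h(\phi')\le\cE_h(\phi)+C\rho\Xi^2\epsilon\le\cE_V(\phi)+C\Xi^4\Lambda^{-1/4}.
\]
Since $\cE_V$ is $1$-strongly convex in $\|\cdot\|_P$, we get $|\psi(0)-X|\le C\Xi^2\Lambda^{-1/8}$. Markov's inequality finishes the proof.
\end{proof}

\subsection{Bounding the cost of a projection}\label{sec:proj}

\begin{theorem}\label{thm:proj}
Let $n\le M\le\rho$ and $q=\Ot(1)$. For $i\le M$, let $C_i\subset\R^{q_i}$, $q_i\le q$, be a convex body with $\BB(0,1/\rho)\subseteq C_i\subseteq\BB(0,\rho)$ and a membership test of cost $\Ot(1)$. Let $B_i\in\R^{q_i\times n}$ and $|v|\le\rho$. Let $z^*$ be the Euclidean projection of $v$ onto $\{z:B_iz\in C_i\text{ for all }i\}$. Then a point within $1/\rho$ of $z^*$ can be computed w.h.p.\ in $\Ot(T(M,n))$ operations.
\end{theorem}

We prove the bound $\Ot(Mn^{\omega-1})$ here and the other bound in Appendix \ref{app}. It suffices to reach accuracy $1/(3\rho)$ with probability $\frac23$. We then make $O(\log\rho)$ runs and return an output that is within $2/(3\rho)$ of more than half of the outputs. Subroutines with a bound on expected cost are cut off at a large multiple of that bound.

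Fix one body $C$. Let $\varphi(y)=\log\int_Ce^{\ip yu}du$. Then $\mu(y)=\nabla\varphi(y)$ and $\Sigma(y)=\nabla^2\varphi(y)$ are the mean and covariance of the law $\propto e^{\ip yu}\mathbf 1_C$. Write $\|y\|_\Sigma^2=y^\top\Sigma y$ and $\gap(u,y)=\max_{u'\in C}\ip y{u'-u}$. We use three known facts:
\begin{itemize}
\item $\varphi$ is self-concordant: $|D^3\varphi[e,e,e]|\le2(D^2\varphi[e,e])^{3/2}$ \cite{BE};
\item $\{u:\|u-\mu(y)\|_{\Sigma(y)^{-1}}\le1\}\subseteq C$, since this is a Dikin ellipsoid of the barrier $\varphi^*$ \cite{BE};
\item $\gap(\mu(y),y)\le q$ \cite{KV}.
\end{itemize}
The last two imply $\|y\|_{\Sigma(y)}\le q$. Call $(u,y)$ \emph{centered} if $\|u-\mu(y)\|_{\Sigma(y)^{-1}}\le\frac12$.

\begin{lemma}\label{lem:centered}
Let $(u,y)$ be centered. Then $u\in C$ and $\gap(u,y)\le2q$. For all $y'$ and all $u'\in C$,
\[
\|y'\|_{\Sigma(y)}\le2\gap(u,y'),\qquad \|u'-u\|_{\Sigma(y)^{-1}}\le5q+2\gap(u',y).
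\]
\end{lemma}

\begin{proof}
The ellipsoid of radius $\frac12$ around $u$ lies in $C$. With the facts above, this gives everything but the last inequality. For that, let $X$ have density $\propto e^{\ip yu}\mathbf 1_C$, and put $t=1/(q+1+\gap(u',y))$. The density of $(1-t)X+tu'$ is at most $(1-t)^{-q}e^{t\gap(u',y)}\le e$ times that of $X$. By Cauchy--Schwarz its mean is within $\sqrt e$ of $\mu(y)$ in the norm $\|\cdot\|_{\Sigma(y)^{-1}}$. That is, $t\|u'-\mu(y)\|_{\Sigma(y)^{-1}}\le2$.
\end{proof}

\begin{lemma}\label{lem:oracle}
Let $\eps\le c$ with $1/\eps=\Ot(1)$. For inputs of norm $e^{\Ot(1)}$, each of the following can be done w.h.p.\ in $\Ot(1)$ operations.
\begin{enumerate}
\item[(i)] Given $y$, find $\hat\mu,\hat\Sigma$ with $\|\hat\mu-\mu(y)\|_{\Sigma(y)^{-1}}\le\eps$ and $(1-\eps)\Sigma(y)\preceq\hat\Sigma\preceq(1+\eps)\Sigma(y)$.
\item[(ii)] Given $a$ and $\Omega\succeq0$ such that $\varphi(y)+\frac12y^\top\Omega y-\ip ay$ has a minimizer of norm $e^{\Ot(1)}$, find $y$ with $\|a-\Omega y-\mu(y)\|_{\Sigma(y)^{-1}}=O(\eps)$.
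\end{enumerate}
\end{lemma}

\begin{proof}
A log-concave density on $C$ can be sampled in time polynomial in $q$ and in the logarithms of $\rho$, the range of the log-density, and the inverse error \cite{LV}. The empirical mean and covariance of $\Ot(1)$ samples give (i).

For (ii), self-concordance gives $\varphi(y')\ge\varphi(y)+\ip{\mu(y)}{y'-y}+t-\log(1+t)$, where $t=\|y'-y\|_{\Sigma(y)}$. Hence $\hat\mu$ is an $O(\eps^2)$-subgradient of $\varphi$ at $y$. Run the ellipsoid method with the cuts $\hat\mu+\Omega y-a$. Within $\Ot(1)$ steps it cuts off an $\eps^2$-minimizer. The query point of that cut is an $O(\eps^2)$-minimizer, so its Newton decrement is $O(\eps)$. Let $y_0$ be the query point with the least estimated decrement, and take $y=y_0+e$ with $e=(\hat\Sigma+\Omega)^{-1}(a-\Omega y_0-\hat\mu)$. Then $a-\Omega y=\hat\mu+\hat\Sigma e$ and $\|e\|_{\Sigma(y_0)}=O(\eps)$. Self-concordance gives the claim.
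\end{proof}

The next lemma is a standard sketching tree; compare \cite{BLN}.

\begin{lemma}\label{lem:tree}
A matrix $G\in\R^{N\times n}$, $N\le\rho^C$, can be preprocessed in $\Ot(Nn)$ operations so that a row can be changed in $\Ot(n)$ operations, and the following query is supported. Given $x$, simulate independent Poisson processes with rates $(Gx)_j^2$, $j\le N$, at expected cost $\Ot(n)$ plus $\Ot(n)$ per arrival. For any adaptive sequence of $\rho^{O(1)}$ operations, the outputs can be coupled w.h.p.\ with exact ones.
\end{lemma}

\begin{proof}
Place the rows $G_j$ at the leaves of a balanced binary tree. Draw independent $\zeta_j\sim N(0,I_p/p)$ with $p=\Ot(1)$, and store $\sum_{j\in I}\zeta_jG_j$ at each node $I$. For a fixed $x$, this gives w.h.p.\ an estimate $\hat a_I$ of each $\sum_{j\in I}(Gx)_j^2$ within a factor $1\pm c/\log\rho$, at cost $\Ot(n)$. Descend from the root, choosing children in proportion to their estimates. Leaf $j$ is reached with a known probability $p_j\ge(Gx)_j^2/(2|Gx|^2)$. Start descents at rate $4\hat a_{\rm root}$, and keep $j$ with probability $(Gx)_j^2/(4\hat a_{\rm root}p_j)\le1$.

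Whenever the estimates are accurate, the output has exactly the required law. So, given $\zeta$, we can couple the run with an exact run up to the first inaccurate estimate. The queries of the exact run are independent of $\zeta$, and a union bound applies to them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:proj} with the bound $\Ot(Mn^{\omega-1})$]
Stack the $B_i$ into $B$, and put $N=Mq$ and $u^*=Bz^*$. There are $J=O(\log\rho)$ phases, in which a parameter $t$ doubles from $\rho^{-4}$ to at least $\rho^5$. Since $z=0$ is strictly feasible, there are multipliers $y^*$, which we take proportional to $t$, with
\[
t(z^*-v)+B^\top y^*=0,\qquad \gap(u_i^*,y_i^*)=0 .
\]
Define $\Gamma(u,y)=\sum_i\big(\gap(u_i,y_i^*)+\gap(u_i^*,y_i)\big)$. It is nonnegative when each $u_i\in C_i$, and it at most doubles when $t$ doubles.

Each phase starts with centered pairs $(\bar u_i,\bar y_i)$ satisfying $\Gamma(\bar u,\bar y)\le80JN$. In the first phase we take $\bar y=0$ and $\bar u_i\approx\mu_i(0)$. This is valid because
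\[
\Gamma(\bar u,0)\le2\rho\sum_i|y_i^*|\le2\rho^2\ip{y^*}{u^*}=2\rho^2t\ip{v-z^*}{z^*}\le1.
\]

\emph{One phase.} Compute $S_i$ with $S_iS_i^\top$ within a factor $2$ of $\Sigma_i(\bar y_i)$. Let $S$ be the block-diagonal matrix they form, and let $G=S^{-1}B$. The state is a vector $\theta$, initially $0$, with one coordinate for each row of $B$. Put $w=\sinh\theta$ coordinatewise. By Lemma \ref{lem:oracle}(ii), with $\Omega=S_iS_i^\top$ and $a=\bar u_i+S_iw_i$, we maintain centered pairs $(u_i,y_i)$ such that
\[
w=S^{-1}(u-\bar u)+S^\top y .
\]
Define $z$ and the residual $g$ by the linear equations
\[
g=S^{-1}u-Gz,\qquad t(z-v)+B^\top y=G^\top g .
\]
The phase runs in continuous time. Coordinate $j$ fires at rate $\lambda_j=\cosh\theta_j+g_j^2$. When it fires, we set $\theta_j\leftarrow\theta_j-g_j/(2\lambda_j)$ and recompute the pair of its block. We stop at a time drawn uniformly from $[0,\tau]$, and pass the current pairs to the next phase. We abort if the number of firings or $\sum_j\cosh\theta_j$ exceeds $N'$. The parameters $\tau$ and $N'$ are fixed below.

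\emph{Progress.} Put $w^*=S^{-1}(u^*-\bar u)+S^\top y^*$. Then
\[
w-w^*=g+G(z-z^*)+S^\top(y-y^*),\qquad G^\top g=t(z-z^*)+B^\top(y-y^*).
\]
Since $Sg+B(z-z^*)=u-u^*$, these give
\begin{equation}\label{eq:key}
\ip g{w-w^*}=|g|^2+t|z-z^*|^2+\ip{u-u^*}{y-y^*}.
\end{equation}
The last term equals $\Gamma(u,y)-\sum_i\gap(u_i,y_i)$, so it is at least $\Gamma(u,y)-2N$.

Consider the hyperbolic-entropy potential \cite{GHS} $\Phi=\sum_j\cosh\theta_j-\ip\theta{w^*}$. A firing changes $\theta_j$ by an amount $e$ with $|e|\le\frac14$, and increases $\Phi$ by at most $(w_j-w_j^*)e+e^2\cosh\theta_j$. By \eqref{eq:key}, the drift of $\Phi$ is at most
\[
-\tfrac12\ip g{w-w^*}+\tfrac14|g|^2\le N-\tfrac14|g|^2-\tfrac12\big(\Gamma+t|z-z^*|^2\big).
\]
Lemma \ref{lem:centered}, applied at $(\bar u_i,\bar y_i)$, gives $\|w^*\|_1\le C\sqrt qJN$. Also
\[
\Phi\ge\tfrac12\sum_j\cosh\theta_j-\sum_j|w_j^*|\log(1+4|w_j^*|).
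\]
Choose $\tau=\Ot(1)$ so that the last sum is at most $N(\tau-1)$. Let $\sigma$ be the abort time of the process run on all of $[0,\tau]$. The rates are bounded before $\sigma$, so Dynkin's formula gives, for $s\le\tau$,
\begin{equation}\label{eq:dynkin}
\tfrac12\E\sum_j\cosh\theta_j(s\wedge\sigma)
+\E\int_0^{s\wedge\sigma}\Big(\tfrac14|g|^2+\tfrac12\Gamma+\tfrac t2|z-z^*|^2\Big)\le2N\tau .
\end{equation}
Thus the expected number of firings is at most $4N\tau^2+8N\tau$. With $N'=CJN\tau^2$, Markov's inequality bounds the abort probability by $1/(10J)$. At the uniform time, the expectation of $\Gamma+t|z-z^*|^2$ on the event of no abort is at most $4N$, again by \eqref{eq:dynkin}. So with probability at least $1-1/(5J)$ the phase ends with
\[
\Gamma+t|z-z^*|^2\le40JN .
\]
This is the hypothesis of the next phase. After the last phase it gives $|z-z^*|\le1/(3\rho)$.

\emph{Size of the numbers.} A centered pair with a given $w_i$ satisfies
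\[
0\le\gap(\bar u_i,y_i)\le2q+\ip{S_i^\top y_i}{w_i-S_i^\top y_i}.
\]
Hence $|S_i^\top y_i|\le|w_i|+\sqrt{2q}\le\rho^C$. This applies also to the exact minimizer in Lemma \ref{lem:oracle}(ii). Now apply the last inequality of Lemma \ref{lem:centered} at $(u_i,y_i)$ to the points $u'=\bar u_i+S_ie$ with $|e|\le\frac14$. It gives $\Sigma_i(y_i)\succeq\rho^{-C}S_iS_i^\top$. Since always $\Sigma_i\preceq\rho^2I$, all inputs to Lemma \ref{lem:oracle} have norm $\rho^{O(J)}=e^{\Ot(1)}$.

\emph{Cost.} We have $z=(tI+G^\top G)^{-1}\big(tv+G^\top(S^{-1}u-S^\top y)\big)$. Once per phase we compute this inverse and its product with $G^\top$, in $\Ot(Mn^{\omega-1})$ operations. A change in one block then updates $z$ in $\Ot(n)$ operations. The rates $\cosh\theta_j$ are kept in a tree of partial sums. The rates $g_j^2$ are simulated by Lemma \ref{lem:tree}, for the matrix $[G,-S^{-1}u]$ and the vector $(z,1)$. The $\Ot(M)$ firings therefore cost $\Ot(Mn)$ in all.
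\end{proof}

\subsection{Bounding the cost for Lipschitz functions}

\begin{lemma}\label{lem:surface}
Let $K$ be a polytope with $m\le\rho$ inequalities and $\BB(0,1/\rho)\subseteq K\subseteq\BB(0,\rho)$. Let $0\le\alpha\le\rho^C$ and $\chi\in\cH^d$ with $\|\chi\|_{L^2}\le\rho^C$. In $\Ot(T(m,d))$ operations one can compute $\phi\in\cH^d$ with $\phi(\TT)\subseteq K$ which w.h.p.\ is at negligible distance from the minimizer of $\frac12\|\phi\|_{P+\alpha}^2-\ip\chi\phi$ under this constraint.
\end{lemma}

\begin{proof}
Normalize the rows of $A$ to $|a_i|=1$, so that $b_i\ge1/\rho$. In the Fourier coordinates of $z=(P+\alpha)^{1/2}\phi$, the problem is a Euclidean projection in dimension $dq$. Its constraints are
\[
\ip{a_i}\phi\in C_i:=\{u\in\cH:\ -\rho\le u(s)\le\min(b_i,\rho)\text{ for all }s\in\TT\}.
\]
Since $\|u\|_\infty\le\|u\|_{L^2}\le\ell\|u\|_\infty$ on $\cH$, the body $C_i$ lies between the balls of radii $1/\rho$ and $\rho\ell$. An element of $\cH$ is a polynomial of degree at most $\ell$ in the sines and cosines of two angles. So non-membership in $C_i$ is an existential sentence over the reals in four variables, which is decidable in $\ell^{O(1)}$ operations \cite{Ren}.

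Apply Theorem \ref{thm:proj}, adding trivial blocks if $m<dq$. If $\epsilon$ is the accuracy, dividing the result by $1+\rho\epsilon$ makes it feasible. We verify feasibility in $\Ot(md)$ operations, and return $0$ if the check fails.
\end{proof}

\begin{lemma}\label{lem:shift}
If $(K,h)$ is regular and $X\sim\nu_h$, then the laws of $X$ and $X+e$ are within TV distance $C\rho^3|e|$.
\end{lemma}

\begin{proof}
Put $t=\rho|e|$. We may assume $t\le\rho^{-2}$. The maps $x\mapsto(1-t)x$ and $x\mapsto(1-t)x+e$ send $K$ into $K$ and move points by at most $2\rho t$. So each image of $X$ has density at most $(1-t)^{-d}e^{4\rho^2t}$ times that of $X$, and is within TV distance $C\rho^2t$ of $X$. Now compare $X+e$ with $(1-t)X+e$, and the latter with $X$.
\end{proof}

\begin{proposition}\label{prop:gauss}
If $K$ is a polytope, $h$ is linear and $(K,h)$ is regular, then $\nu_h$ can be sampled with negligible TV error in $\Ot(T(m,d))$ operations.
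\end{proposition}

\begin{proof}
Compute $\psi$ by Lemma \ref{lem:surface}. Output $\psi(0)+\sigma Z$, with $Z\sim N(0,I)$ and $\sigma$ negligible. Choose $k$ and the accuracy of the projection so that the errors of Proposition \ref{prop:ps} and Lemma \ref{lem:surface} are negligible compared with $\sigma$. Then the output is close in TV to $X^*+\sigma Z$, which is close to $X^*$ by Lemma \ref{lem:shift}.
\end{proof}

A linear $f$ is determined by $d+1$ evaluations, so this proves the last claim of Theorem \ref{thm:main}.

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Consider Algorithm 1, and write $\lambda=1+1/\eta$ and $\pi_y=\pi_{\lambda,y/\eta}$. Weighting the pair $(x',x'')$ by $e^{f(x'')-f(x')-1}$ gives $x'$ the law $\pi_y$. The total weight is at least $1/e$, by Jensen's inequality. By concentration for $\lambda$-strongly log-concave measures \cite{BGL}, $f(x'')-f(x')$ is centered and sub-Gaussian with variance parameter $2\eta L^2\le2/(C\log\rho)$. So capping the weight at $1$ removes negligible mass, and step 2 samples $\pi_y$ with negligible error.

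With exact steps, the chain is a Gibbs sampler that preserves $\pi_{1,0}$. The relative Fisher information of $\pi_y$ with respect to $\pi_{y'}$ is $|y-y'|^2/\eta^2$. The Talagrand and log-Sobolev inequalities \cite{BGL} therefore give
\[
W_2(\pi_y,\pi_{y'})\le\frac{|y-y'|}{\eta\lambda}=\frac{|y-y'|}{1+\eta}.
\]
So each iteration contracts the $W_2$ distance to $\pi_{1,0}$, initially at most $1$, by the factor $1/(1+\eta)$. Before the last iteration this distance is negligible compared with $\sqrt\eta$. The Gaussian step of the last iteration turns it into a negligible TV distance. In total we make $\Ot(1+L^2)$ evaluations and calls to Proposition \ref{prop:gauss}, and w.h.p.\ all tilts $y/\eta$ have norm $\rho^{O(1)}$.
\end{proof}

\subsection{Bounding the cost for smooth functions}

In the next two lemmas $K\subseteq\BB(0,R')$ is a polytope, $(K,h)$ is regular, $h$ is $\beta'$-smooth, and $\max\{1,\beta',\beta'R'\}\le\kappa\le\rho$. For $x\in K$ we have $\BB((1-\epsilon)x,\epsilon/\rho)\subseteq K$. Finite differences in this ball give $\nabla h(x)$ with negligible error, using $d+1$ evaluations and $O(d^2)$ operations. We call this a \emph{gradient}.

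\begin{lemma}\label{lem:agd}
Given $\xi$ of norm at most $\rho^C$ and $\eps\in[\rho^{-C},1]$, one can compute $\psi(0)$ within $\eps$ w.h.p., using $\Ot(\sqrt\kappa)$ calls to Lemma \ref{lem:surface}, $\Ot(\kappa/\eps)$ gradients, and $\Ot(d)$ further operations per gradient.
\end{lemma}

\begin{proof}
In this proof $\|\cdot\|$ is the $L^2$ norm on $\cH^d$. Write $h=h_0+\ip{g_0}\cdot$, where $g_0$ is the computed gradient at $0$. Then $|\nabla h_0|\le2\kappa$ on $K$. Let $\cQ(\phi)=\frac12\|\phi\|_P^2-\ip{\xi-g_0}\phi$ for feasible $\phi$, and $+\infty$ otherwise. It is $1$-strongly convex.

\emph{Quadrature.} Divide $\TT$ into $N$ equal squares and draw an independent uniform point $s_j$ in each. Put
\[
F_j(\phi)=\ell^2h_0(\phi(s_j)),\qquad F=\frac1N\sum_jF_j,\qquad \Psi=F+\cQ .
\]
Let $\mathbf e(s)$ list the values at $s$ of an orthonormal basis of $\cH$. It has norm at most $1$ and is $1$-Lipschitz, so $\psi$ is $\ell R'$-Lipschitz. Hence $s\mapsto\nabla h_0(\psi(s))\otimes\mathbf e(s)$ is $\Ot(\kappa)$-Lipschitz. The difference between $\nabla F(\psi)$ and the gradient of $\int h_0$ at $\psi$ is thus a sum of $N$ independent centered vectors of norm $\Ot(\kappa N^{-3/2})$. W.h.p.\ it has norm $\Ot(\kappa/N)$. By strong convexity, the minimizer $x^*$ of $\Psi$ is within this distance of $\psi$. Take $N=\Ot(\kappa/\eps)$ so that the distance is at most $\eps/2$.

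\emph{Minimizing $\Psi$.} Each $F_j$ is convex and $\bar\kappa$-smooth on the feasible set, with $\bar\kappa=\ell^2\kappa$. Let $\tau=1/(2\sqrt{\bar\kappa})$. Start from $x=z=0$ and iterate
\[
u=(1-\tau)x+\tau z,\qquad
z^+=\operatorname*{arg\,min}_{z'}\Big\{\ip g{z'}+\cQ(z')+\frac{1-\tau}{2\tau}\|z'-z\|^2\Big\},\qquad
x^+=(1-\tau)x+\tau z^+.
\]
All these points are feasible. The steps are grouped into epochs of length $\lceil3/\tau\rceil$. If $\tilde x$ is the value of $x$ at the start of the epoch, then $g$ is $\nabla F(\tilde x)$ plus the average of $\nabla F_j(u)-\nabla F_j(\tilde x)$ over $n_0$ independent uniform indices $j$.

Smoothness of $F$, convexity, and the optimality of $z^+$ give
\begin{gather*}
\Psi(x^+)\le(1-\tau)\Psi(x)+\tau\big[F(u)+\ip{\nabla F(u)}{z^+-u}+\cQ(z^+)\big]+\tfrac18\|z^+-z\|^2,\\
\tau\big[\ip g{z^+-x^*}+\cQ(z^+)-\cQ(x^*)\big]\le\tfrac{1-\tau}2\big(\|z-x^*\|^2-\|z^+-z\|^2\big)-\tfrac12\|z^+-x^*\|^2 .
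\end{gather*}
Put $\cL=\Psi(x)-\Psi(x^*)+\frac12\|z-x^*\|^2$ and $e=g-\nabla F(u)$. Combining the two lines gives
\[
\cL^+\le(1-\tau)\cL+\tau\ip e{x^*-z^+}-\tfrac14\|z^+-z\|^2,\qquad\text{so}\qquad
\E\cL^+\le(1-\tau)\cL+\tau^2\E\|e\|^2 .
\]

To bound $e$, let $D_j$ be the Bregman divergence of $F_j$ at $x$ from $x^*$. Let $H_t$ be its Hessian at $x^*+tv$, where $v=x-x^*$; by approximation we may assume that it exists. Then $D_j=\int_0^1(1-t)\ip v{H_tv}\,dt$ and $\|H_tv\|^2\le\bar\kappa\ip v{H_tv}$. Split $\int_0^1H_tv\,dt$ at $1-\bar\kappa^{-1/2}$ and use Cauchy--Schwarz on the first part. This gives
\[
\|\nabla F_j(x)-\nabla F_j(x^*)\|^2\le C\bar\kappa\log\bar\kappa\,(D_j+\|v\|^2).
\]
The average over $j$ of $D_j+\frac12\|v\|^2$ is at most $\cL$. The same holds at $\tilde x$, with the value $\tilde\cL$ at the start of the epoch. Also $\|\nabla F_j(u)-\nabla F_j(x)\|^2\le\bar\kappa^2\tau^2\|z-x\|^2\le\bar\kappa\cL$. Hence
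\[
\E\|e\|^2\le C\bar\kappa\log\bar\kappa\,(\cL+\tilde\cL)/n_0 .
\]
With $n_0=\lceil C\tau^{-1}\log\bar\kappa\rceil$ we get $\E\cL^+\le(1-\tau/2)\cL+\tau\tilde\cL/8$, so each epoch halves $\E\cL$.

On the feasible set $\cL$ is bounded by $\rho^{O(1)}$ and is $\rho^{O(1)}$-Lipschitz. So the errors in gradients and projections add only a negligible term to the recursion, and $O(\log\rho)$ epochs make $\E\cL$ negligible. Markov's inequality then gives $\|x-x^*\|\le\eps/2$ w.h.p. An epoch uses $\Ot(\sqrt\kappa)$ projections and $N+\Ot(\kappa)$ gradients.
\end{proof}

\begin{lemma}\label{lem:lazy}
The law $\nu_h*N(0,I)$ can be sampled with negligible TV error, using $\Ot(\sqrt\kappa)$ calls to Lemma \ref{lem:surface} and $\Ot(\kappa)$ gradients in expectation.
\end{lemma}

\begin{proof}
Draw $\xi$ and let $X=\psi(0)$. By Proposition \ref{prop:ps} it suffices to sample from $N(X,I)$. For $0\le j\le C\log\rho$, let $X_j$ be the output of Lemma \ref{lem:agd} with accuracy $2^{-j}/(C\sqrt{\log\rho})$. We fix the randomness of all these runs in advance, but compute $X_j$ only when it is needed.

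Consider the following trial. Draw $Z\sim N(0,I)$ and a uniform $U\in[0,1]$, and accept $X_0+Z$ if
\[
1+\log U\le\ip Z{X-X_0}.
\]
Without the cap at $1$, the acceptance weight is $e^{\ip Z{X-X_0}-1}$. It turns the law of $X_0+Z$ into $N(X,I)$ and has mean at least $1/e$. The cap removes negligible mass, by the accuracy of $X_0$.

Since $Z$ is independent of $X$ and the $X_j$, w.h.p.\ $|\ip Z{X-X_j}|\le2^{-j}$ for all $j$. So the test can be decided at the first $j$ for which
\[
|1+\log U-\ip Z{X_j-X_0}|>2^{-j}.
\]
The density of $\log U$ is at most $1$. Therefore level $j+1$ is needed with probability at most $2^{1-j}$, and the test stays undecided with negligible probability. Level $j$ uses $\Ot(2^j\kappa)$ gradients. Summing over the $O(\log\rho)$ levels and trials proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Let $X\sim\pi_{1,0}$ and $Y_j=X+2^{-j/2}Z_j$, with independent standard Gaussians $Z_j$. Given $Y_0,\dots,Y_{j-1}$, the law of $X$ is $\pi_{2^j,v}$ with $v=\sum_{i<j}2^iY_i$. So Algorithm 2 with exact steps generates the sequence $(Y_j)$. By Lemma \ref{lem:shift}, its last term is at negligible TV distance from $\pi_{1,0}$.

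After scaling by $\sqrt\lambda$, step 1 is the task of Lemma \ref{lem:lazy}, with $R'=\sqrt\lambda$ and $\beta'=\beta/\lambda$. We may take $\kappa=1+\beta$ at every stage. W.h.p.\ all tilts have norm $\rho^{O(1)}$; otherwise we stop and return $0$. Over the $O(\log\rho)$ stages the expected cost is $\Ot(d\kappa)$ evaluations and $\Ot(\sqrt\kappa\,T(m,d)+d^2\kappa)$ operations. Undoing the normalization $R=1$ gives the theorem.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ADG} S.~Albeverio, F.~C.~De Vecchi, M.~Gubinelli. Elliptic stochastic quantization. \emph{Ann.\ Probab.} 48, 2020.
\bibitem{BGL} D.~Bakry, I.~Gentil, M.~Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.
\bibitem{BLL} J.~van den Brand, Y.~T.~Lee, Y.~P.~Liu, T.~Saranurak, A.~Sidford, Z.~Song, D.~Wang. Minimum cost flows, MDPs, and $\ell_1$-regression in nearly linear time for dense instances. STOC 2021.
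\bibitem{BLN} J.~van den Brand, Y.~T.~Lee, D.~Nanongkai, R.~Peng, T.~Saranurak, A.~Sidford, Z.~Song, D.~Wang. Bipartite matching in nearly-linear time on moderately dense graphs. FOCS 2020.
\bibitem{BE} S.~Bubeck, R.~Eldan. The entropic barrier: a simple and optimal universal self-concordant barrier. COLT 2015.
\bibitem{CK} Y.~Chen, Y.~Kook. On two proofs of $d^2$ mixing of weighted Dikin walks. arXiv:2608.28566.
\bibitem{CLS} M.~B.~Cohen, Y.~T.~Lee, Z.~Song. Solving linear programs in the current matrix multiplication time. STOC 2019.
\bibitem{CT} J.~M.~Combes, L.~Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators. \emph{Comm.\ Math.\ Phys.} 34, 1973.
\bibitem{Dev} L.~Devroye. \emph{Non-Uniform Random Variate Generation}. Springer, 1986.
\bibitem{Eld} R.~Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{GAFA} 23, 2013.
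\bibitem{GHS} U.~Ghai, E.~Hazan, Y.~Singer. Exponentiated gradient meets gradient descent. ALT 2020.
\bibitem{GLL} S.~Gopi, Y.~T.~Lee, D.~Liu. Private convex optimization via exponential mechanism. COLT 2022.
\bibitem{GSTY} A.~Gu, B.~Shi, K.~Tian, H.~Yang. Polytope sampling at the speed of isoperimetry. arXiv:2610.23775.
\bibitem{JC} M.~Jiang, Y.~Chen. Regularized Dikin walks for sampling truncated logconcave measures, mixed isoperimetry and beyond worst-case analysis. COLT 2025.
\bibitem{KV} A.~T.~Kalai, S.~Vempala. Simulated annealing for convex optimization. \emph{Math.\ Oper.\ Res.} 31, 2006.
\bibitem{KN} R.~Kannan, H.~Narayanan. Random walks on polytopes and an affine interior point method for linear programming. \emph{Math.\ Oper.\ Res.} 37, 2012.
\bibitem{KLP} A.~Klein, L.~J.~Landau, J.~F.~Perez. Supersymmetry and the Parisi--Sourlas dimensional reduction: a rigorous proof. \emph{Comm.\ Math.\ Phys.} 94, 1984.
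\bibitem{Kook} Y.~Kook. Beyond the $d^{2.5}$-mixing bound for Dikin walks on polytopes. arXiv:2607.13943.
\bibitem{Lan} G.~Lan. An optimal method for stochastic composite optimization. \emph{Math.\ Program.} 133, 2012.
\bibitem{LST} Y.~T.~Lee, R.~Shen, K.~Tian. Structured logconcave sampling with a restricted Gaussian oracle. COLT 2021.
\bibitem{LS} Y.~T.~Lee, A.~Sidford. Efficient inverse maintenance and faster algorithms for linear programming. FOCS 2015.
\bibitem{LSZ} Y.~T.~Lee, Z.~Song, Q.~Zhang. Solving empirical risk minimization in the current matrix multiplication time. COLT 2019.
\bibitem{LPST} Y.~P.~Liu, R.~Peng, A.~Stepin, C.~Tang. Near-optimal oracle bounds for isotropic rounding. arXiv:2610.06706.
\bibitem{LPT} Y.~P.~Liu, R.~Peng, C.~Tang, A.~Weng, J.~Yang. Adaptive matrix sparsification and applications to empirical risk minimization. arXiv:2512.02003.
\bibitem{LV} L.~Lov\'asz, S.~Vempala. Fast algorithms for logconcave functions: sampling, rounding, integration and optimization. FOCS 2006.
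\bibitem{MV} O.~Mangoubi, N.~K.~Vishnoi. Sampling from log-concave distributions over polytopes via a soft-threshold Dikin walk. arXiv:2206.09384.
\bibitem{MV24} O.~Mangoubi, N.~K.~Vishnoi. Faster sampling from log-concave densities over polytopes via efficient linear solvers. arXiv:2409.04320.
\bibitem{NR} H.~Narayanan, A.~Rakhlin. Efficient sampling from time-varying log-concave distributions. \emph{JMLR} 18, 2017.
\bibitem{NN} J.~Nelson, H.~L.~Nguyen. OSNAP: faster numerical linear algebra algorithms via sparser subspace embeddings. FOCS 2013.
\bibitem{Nit} A.~Nitanda. Stochastic proximal gradient descent with acceleration techniques. NeurIPS 2014.
\bibitem{OAI} OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, github.com/openai/math, 2026.
\bibitem{PS} G.~Parisi, N.~Sourlas. Random magnetic fields, supersymmetry, and negative dimensions. \emph{Phys.\ Rev.\ Lett.} 43, 1979.
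\bibitem{Ren} J.~Renegar. On the computational complexity and geometry of the first-order theory of the reals, Part I. \emph{J.\ Symbolic Comput.} 13, 1992.
\bibitem{LP} \emph{Solving linear programs in truly matrix multiplication time}. arXiv:2612.24403.
\bibitem{Wai} M.~J.~Wainwright. Fast score-based sampling via log-concave reductions. arXiv:2512.24152.
\end{thebibliography}

\appendix

\section{Proof of Theorem \ref{thm:proj} for tall matrices}\label{app}

We prove the bound $\Ot(Mn+\sqrt M\,n^2)$. First make the objective linear. Add variables $z_j'$ and planar blocks $z_j^2-1\le z_j'\le\rho^2$, and maximize $\ip vz-\frac12\sum_jz_j'$. A feasible point within $\epsilon^2/2$ of the maximum has $|z-z^*|\le\epsilon$. After renaming, we must maximize a linear function $\ip pz$ to negligible error over a bounded set $\{z:B_iz\in C_i\}$, on which $|\ip pz|\le\rho^{O(1)}$.

Let $4^J\in[M,4M)$, $\eps=c_0/(J+1)^2$ and $\alpha=\eps/(J+1)$, where $c_0$ is a small constant.

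\paragraph{State.}
We keep $z$, $y$ and a target vector $p'$. Each block has an anchor $\bar y_i$, and estimates $\bar\mu_i$ and $S_iS_i^\top$ of $\mu_i(\bar y_i)$ and $\Sigma_i(\bar y_i)$, with accuracy $\eps^2$ in Lemma \ref{lem:oracle}(i). It also has a \emph{debt} $D_i\in[0,\eps]$. Put $G=S^{-1}B$ and $H=G^\top G$. The invariants are
\begin{gather}
S_i^{-1}(B_iz-\bar\mu_i)=S_i^\top(y_i-\bar y_i)+D_iw_i+\nu_i,\qquad |w_i|\le1,\quad|\nu_i|\le\eps^2,\label{eq:I1}\\
\|B^\top y-p'\|_{H^{-1}}\le\alpha/10 .\label{eq:I2}
\end{gather}

\paragraph{A step.}
\begin{enumerate}
\item Move $p'$ by at most $\alpha/4$ in $\|\cdot\|_{H^{-1}}$.
\item Each block pays an instalment $d_i$, defined below: $D_i\leftarrow D_i-d_i$ and $y_i\leftarrow y_i+d_iS_i^{-\top}w_i$. We will have $(\sum d_i^2)^{1/2}\le\alpha/10$, so that $e=p'-B^\top y$ satisfies $\|e\|_{H^{-1}}\le\alpha/2$.
\item Find $\Delta$ with $\|\Delta-H^{-1}e\|_H\le\alpha/20$. Draw a random diagonal matrix $Z\succeq0$ with $\E Z=I$ and, w.h.p., $G^\top ZG=(1\pm\frac1{50})H$ in the semidefinite order. Update
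\[
z\leftarrow z+\Delta,\qquad y\leftarrow y+S^{-\top}ZG\Delta,\qquad \nu\leftarrow\nu+(I-Z)G\Delta .
\]
\end{enumerate}
This preserves the identity in \eqref{eq:I1}, and $|G\Delta|\le\alpha$. The new value of $B^\top y-p'$ is $G^\top ZG\Delta-e$, which has $H^{-1}$-norm at most $0.07\alpha$.

\paragraph{Refreshing blocks.}
After step $s$, let the \emph{level} $j$ be the largest integer $j\le J$ such that $2^j$ divides $s$. If $j=J$, refresh all blocks. Otherwise refresh those refreshed at some time in $(s-2^j,s)$, and all others with $|G_i(z_s-z_{s-2^j})|\ge\alpha$.

There are at most $4^j$ blocks of the second kind. Those of the first kind are among the blocks refreshed at the times $s-2^{j'}$, $j'<j$. By induction, at most $2\cdot4^j$ blocks are refreshed. The time since the last refresh of a block splits into at most $J$ dyadic windows, in each of which the block moved by less than $\alpha$, and at most one more step. So $G_iz$ has moved by at most $(J+1)\alpha=\eps$ since that refresh. Subtracting \eqref{eq:I1} at the two times gives $|S_i^\top(y_i-\bar y_i)|\le3\eps$.

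To refresh block $i$, set $\bar y_i=y_i$, compute new estimates, set $\nu_i=0$, and add $C_0\eps^2$ to $D_i$. Then define $w_i$ by \eqref{eq:I1}. By self-concordance, the old estimates satisfy
\[
\big|S_i^{-1}(\mu_i(y_i)-\bar\mu_i)-S_i^\top(y_i-\bar y_i)\big|=O(\eps^2),
\]
and the local norm changes by a factor $1+O(\eps)$. So the new $|S_i^{-1}(B_iz-\bar\mu_i)|$ is at most the old debt plus $O(\eps^2)$. Hence $|w_i|\le1$ for a suitable absolute constant $C_0$. The matrix $H$ changes by a factor $1\pm O(\eps)$, so \eqref{eq:I2} is restored.

Debt added at level $j$ is paid in equal instalments over the next $2^j$ steps. At most one debt per level is outstanding in each block. Thus $D_i\le(J+1)C_0\eps^2\le\eps$ and
\[
\Big(\sum_id_i^2\Big)^{1/2}\le\sum_{j\le J}\sqrt{2\cdot4^j}\;\frac{C_0\eps^2}{2^j}=\sqrt2\,C_0c_0\,\alpha\le\frac\alpha{10}.
\]
When a debt ends, its block is refreshed again. So $d_iw_i$ changes only at refreshes of block $i$.

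\paragraph{The path.}
Start at $z=0$, and find $y_i$ with $\|\mu_i(y_i)\|_{\Sigma_i(y_i)^{-1}}=O(\eps^2)$ by Lemma \ref{lem:oracle}(ii), with $a=0$ and $\Omega=0$. Both this $y_i$ and the exact minimizer have norm at most $\rho\gap(0,y_i)\le2q\rho$. Treat time $0$ as a refresh of level $J$, and put $p'=p_0:=B^\top y$.

At all times $\|p'\|_{H^{-1}}\le\alpha+|S^\top y|\le3q\sqrt M$. So one step may multiply $p'$ by $1\pm\alpha/(12q\sqrt M)$. We shrink $p'$ to $\rho^{-C}p_0$, switch to $\rho^{-C}p$, and then grow it to $\rho^Cp$. The switch is a legal step. Indeed, the ellipsoid $\{z':\|z'-z\|_H\le\frac12\}$ is feasible, and $p_0$ and $p$ are bounded by $\rho^{O(1)}$ on the feasible set. There are $\Ot(\sqrt M)$ steps in all, and $\Ot(M)$ block refreshes.

Put $y^\circ=y+S^{-\top}GH^{-1}(p'-B^\top y)$. Then $B^\top y^\circ=p'$, and each pair $(B_iz,y_i^\circ)$ is centered. So $z$ is feasible, and every feasible $z'$ satisfies
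\[
\ip{p'}{z'-z}\le\sum_i\gap(B_iz,y_i^\circ)\le2qM .
\]
At the end of the path this is the required accuracy. At all times we also have $\sum_i\gap(0,y_i^\circ)\le\ip{p'}z+2qM$, so $|y_i^\circ|\le\rho^{O(1)}$. Lemma \ref{lem:centered} then gives $\Sigma_i(y_i^\circ)\succeq\rho^{-O(1)}I$. Hence $|y_i|\le\rho^{O(1)}$, and Lemma \ref{lem:oracle} is applicable.

\paragraph{Drawing $Z$.}
Let $\tilde G$ consist of the nonzero rows of $Z^{1/2}G$ from the previous step. For the first step use an independent subspace embedding of $G$. Then $\tilde H=\tilde G^\top\tilde G=(1\pm\frac1{40})H$. Draw
\[
\Delta\sim N(\tilde H^{-1}e,\ \alpha^2\rho^{-4}\tilde H^{-1}),\qquad x_l\sim N(0,\tilde H^{-1})\quad(l\le C\log\rho),
\]
independently. W.h.p.\ $\Delta$ has the accuracy required in step 3. For a large $\Theta=\Ot(1)$ and each row $a$ of $G$, put
\[
\lambda_a=\Theta\Big(\sum_l(Gx_l)_a^2+\sqrt M\,(G\Delta)_a^2+M^{-1/2}\Big),\qquad Z_{aa}=\mathrm{Poisson}(\lambda_a)/\lambda_a .
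\]
W.h.p.\ $\lambda_a$ is at least $\Theta$ times the leverage score of row $a$. The matrix Chernoff bound then gives the condition on $G^\top ZG$. Also $\sum_a\lambda_a=\Ot(n+\sqrt M)$ w.h.p., so Lemma \ref{lem:tree} draws $Z$ in $\Ot(n^2+n\sqrt M)$ operations.

Each coordinate of $\nu$ is a compensated Poisson martingale. Its jumps are at most $1/(2\Theta)$, and its conditional variance is at most $1/(\Theta\sqrt M)$ per step. There are at most $2\sqrt M$ steps between refreshes. Freedman's inequality gives $|\nu_i|\le\eps^2$ w.h.p., which completes the induction for \eqref{eq:I1}.

\paragraph{Remaining costs.}
The vector $\sum_id_iG_i^\top w_i$ changes only at refreshes, and $Z$ is sparse. So $B^\top y$ is maintained within the cost above, and each $y_i$ is computed only when needed.

To find the blocks that moved at level $j$, temporarily zero the rows of the blocks refreshed in the window. Run Lemma \ref{lem:tree} for unit time on $\sqrt\Theta\,(z_s-z_{s-2^j})/\alpha$, and test exactly each block returned. A block that moved by $\alpha$ has rate at least $\Theta$, and the total rate is at most $\Theta4^j$. The cost is $\Ot(4^jn)$.

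Finally we must solve systems in $\tilde H$. Fix a sparse oblivious subspace embedding $\mathcal R$ of constant distortion, with $\Ot(n)$ rows and $\Ot(1)$ nonzero entries per column \cite{NN}. Maintain $\mathcal RG$ and the inverse of $(\mathcal RG)^\top\mathcal RG$. A refresh at level $j$ changes this Gram matrix by rank $\Ot(4^j)$, and the factors of the change cost $\Ot(4^jn)$. Using the Woodbury formula, or recomputing if the rank exceeds $n$, the new inverse costs
\[
\Ot\big(n^2\min(4^j,n)^{\omega-2}\big)=\Ot(2^jn^2).
\]
With this preconditioner, $O(\log\rho)$ Richardson iterations apply a symmetric linear operator $\mathcal N=(1\pm\rho^{-C})\tilde H^{-1}$, at cost $\Ot(n^2+n\sqrt M)$. We output $\Delta=\mathcal N(e+\alpha\rho^{-2}\tilde G^\top\zeta)$ and $x_l=\mathcal N\tilde G^\top\zeta_l$, with standard Gaussians $\zeta,\zeta_l$. These Gaussian vectors are at negligible TV distance from the ones specified above. Following \cite{LS}, we can therefore couple the run w.h.p.\ with a run that is independent of $\mathcal R$. For that run, $\mathcal R$ embeds every matrix $G$ that occurs, w.h.p.

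Level $j$ occurs $\Ot(\sqrt M/2^j)$ times. Summing over the steps and levels gives $\Ot(Mn+\sqrt M\,n^2)$ operations. \qed

\end{document}
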